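\documentclass[a4paper,12pt,reqno]{amsart}
\title{Forms representing forms: Substitutions of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\numberwithin{lem}{section}

\def\B#1{\mathbf{#1}}
\def\F#1{\mathfrak{#1}}
\def\C#1{\mathcal{#1}}
\def\D{\,\mathrm{d}}
\def\ee{\mathrm{e}}
\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\oo{\mathfrak o}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
Let $F$ be a form of degree $d$ over a number field. We count the representations of a form $\psi(t_1,\dots,t_m)$ as $F(x_1(\B t),\dots,x_s(\B t))$, where the $x_i$ are integral forms of degree $e$, and obtain the expected asymptotic formula with a number of variables that depends only on $d$ and $m$. The method also yields a local-global principle for rational curves with arbitrarily many prescribed points and jets on smooth hypersurfaces in at least $2^{d+4}d^7$ variables. In particular, $R$-equivalence on such a hypersurface is determined locally and has finitely many classes.
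\end{abstract}

\maketitle

\section{Introduction}

The circle method gives a good account of a single homogeneous equation in many variables. Let $F$ be a form of degree $d$ in $s$ variables, with affine singular locus $\sing F$. Birch \cite{birch} found an asymptotic formula for the number of integral zeros of $F$ when $s-\dim\sing F>2^d(d-1)$, and by Skinner \cite{skinner} (see also \cite{FM}) the same condition suffices over every number field. Brandes \cite{FRF,def} went from points to linear spaces by counting solutions of the identity
\begin{equation}\label{rep}
F(x_1(\B t),\dots,x_s(\B t))=\psi(\B t)
\end{equation}
in linear forms $x_i$ in $\B t=(t_1,\dots,t_m)$. For coefficients of comparable sizes, her result requires that $s-\dim\sing F>2^d(d-1)\binom{m+d-1}{d}$.

Many questions about rational points call for substitutions of higher degree. For instance, the degree of a curve that is to pass through many given points cannot be bounded in advance. Put $r_k=\binom{m+k-1}{k}$. If the $x_i$ have degree $e$, then \eqref{rep} is a system of $r_{de}$ equations, and an argument that treats these one at a time needs $s$ to be proportional to $r_{de}$. General theorems on systems such as \cite{birch,RM} do not help, because the system contains the form $F(\B x(\B t_0))$ for every $\B t_0$, and this form involves only $s$ linear combinations of the unknowns. Over a finite field, Browning and Vishe \cite{BV} treat $m=2$ with $s$ independent of $e$, since the problem is then a single equation over a global field. For $m\ge3$ the geometric results of Browning and Yamagishi \cite{BY} and Mishra \cite{mishra} need $s$ to grow with $e$, although \cite{mishra} announces stronger geometric results by Hase-Liu. Over the integers, already the case $m=2$ is an equation over the two-dimensional ring $\Z[t]$.

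Our first aim is to remove the dependence on $e$ in the arithmetic problem. Let $K$ be a number field of degree $n$ with ring of integers $\oo$, and let $W_k$ be the lattice of forms of degree $k$ in $\oo[\B t]$. Fix a smooth, compactly supported weight $w\ge0$ on $(W_e\otimes\R)^s$, not identically zero. For $\psi\in W_{de}$ let $N_w(F;\psi;P)$ be the sum of $w(\B x/P)$ over all solutions $\B x\in W_e^s$ of \eqref{rep}. For a rational prime $p$ put
\[
\chi_p=\lim_{l\to\infty}p^{ln(r_{de}-sr_e)}\,\#\{\B x\in (W_e/p^lW_e)^s: F(\B x)\equiv\psi \ (\mathrm{mod}\ p^l)\}.
\]
Let $\chi_\infty$ be the density at $P^{-d}\psi$ of the image of the measure $w(\B x)\D\B x$ under $F$, all lattices having covolume $1$. A solution of \eqref{rep} is \emph{non-singular} if the Jacobian of the $r_{de}$ coefficient equations has full rank there.

\begin{thm}\label{thm:rep}
Let $d\ge2$ and $m,e\ge1$, and let $F\in\oo[x_1,\dots,x_s]$ be a form of degree $d$ with
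\[
s-\dim\sing F\ge 2^{d+4}d^{3m-1}.
\]
Then there is a $\delta>0$ such that, uniformly in $\psi\in W_{de}$,
\[
N_w(F;\psi;P)=P^{n(sr_e-dr_{de})}\Big(\chi_\infty\prod_p\chi_p+O(P^{-\delta})\Big).
\]
The density defining $\chi_\infty$ is continuous and the product converges absolutely. One has $\chi_p>0$ if \eqref{rep} has a non-singular solution over $\oo\otimes\Z_p$, and $\chi_\infty>0$ if $F(\B x)=P^{-d}\psi$ has a non-singular solution over $K\otimes\R$ with $w(\B x)>0$.
\end{thm}

The implied constant and $\delta$ may depend on $e$ and $K$, but the number of variables does not. Its exponential growth in $m$ is unavoidable. Indeed, if $s<d^m$ then the exponent $sr_e-dr_{de}$ is negative for large $e$, and the formula fails for $\psi=0$. For $e=1$ the bound of \cite{def} is the better one. In the definite case the weight can be dispensed with.

\begin{cor}\label{cor:def}
Suppose in addition that $K=\Q$ and that $F$ is positive definite. Let $\psi\ne0$, and let $|\psi|$ be the largest modulus of its coefficients. Then the total number of solutions of \eqref{rep} in integral forms of degree $e$ is
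\[
|\psi|^{(sr_e-dr_{de})/d}\Big(\chi_\infty\prod_p\chi_p+O(|\psi|^{-\delta})\Big),
\]
where $\chi_\infty$ is the unweighted density of real representations of $\psi/|\psi|$.
\end{cor}

Uniformity in $e$ is what one needs in order to construct rational curves over $K$. Over local fields, Koll\'ar \cite{K99,K04} has produced many rational curves by deformation theory, but their degrees depend on the variety and on the points to be joined. Our second theorem passes from such local curves to a global one. Recall that a morphism $f:\P^1\to X$ is \emph{very free} if $f^*T_X$ is ample.

\begin{thm}\label{thm:int}
Let $X\subset\P^{s-1}$ be a smooth hypersurface of degree $d\ge2$ over a number field $K$, where
\[
s\ge 2^{d+4}d^7.
\]
Let $Z\subset\P^1_K$ be a non-empty finite subscheme and $\varphi:Z\to X$ a $K$-morphism. If $\varphi$ extends to a very free morphism $\P^1\to X$ over every completion $K_v$, then it extends to a very free morphism over $K$.
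\end{thm}

The scheme $Z$ may have any length, need not be reduced, and may contain closed points of any degree. The theorem thus reduces weak approximation for $X$ over $K(t)$ to the corresponding problems over the fields $K_v(t)$.

Two rational points are \emph{$R$-equivalent} if they can be joined by a chain of rational curves over the ground field. It is an open question whether $X(K)/R$ is finite for every smooth projective rationally connected variety over a number field (see \cite[Question 10.12]{CT} and \cite{K04}). Zhang \cite{zhang} has recently used conics to show that, on a smooth complete intersection of sufficiently large dimension, the rational points of some dense open subset lie in finitely many classes. For hypersurfaces we can treat all points and identify the classes.

\begin{cor}\label{cor:R}
Let $X$ be as in Theorem~\ref{thm:int}. A finite subset of $X(K)$ lies in the image of $\P^1(K)$ under a single $K$-morphism $\P^1\to X$ if and only if its points are $R$-equivalent over every $K_v$. The map
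\[
X(K)/R\longrightarrow\prod_v X(K_v)/R
\]
is a bijection of finite sets. If $s$ is sufficiently large in terms of $d$, the right-hand side is the product of the sets $\pi_0(X(K_v))$ over the real places $v$.
\end{cor}

We do not approximate the $r_{de}$ frequencies separately. They are regarded as one functional $\alpha$ on $W_{de}$, to which we attach a height $M(\alpha)$, an arithmetic substitute for the rank of a Hankel matrix. Two estimates for this height have exponents independent of $e$. The exponential sum is bounded by a negative power of $M(\alpha)$ (Lemma~\ref{lem:weyl}), and the functionals of height at most $M$ fill at most a fixed power of $M$ small cubes (Lemma~\ref{lem:cover}). The first estimate starts from Weyl differencing in unequal boxes, as in \cite{def}, and then gains at every scale of Davenport's shrinking argument. The second is modelled on the Feng--Rao decoding algorithm \cite{FR}. Its device of studying the difference of two large frequencies also occurs in the work of Rydin Myerson \cite{RM}. In Section~\ref{sec:int} we follow Browning and Heath-Brown \cite{BHB} in treating equations of differing degrees from the top down.

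\section{Setup}

\textbf{Notation.} Implied constants may depend on $K,F,m,e,w,\eps$, and in Section~\ref{sec:int} on the interpolation data. Statements involving $\eps$ hold for every $\eps>0$, and $\delta$ is a small positive number that may change from line to line. We write $\ee(z)=\exp(2\pi iz)$.

Fix a $\Z$-basis of $\oo$ containing $1$. Its products with the monomials form the \emph{standard basis} of $W_k$, and $|\cdot|$ is the associated maximum norm. For $\alpha\in\Hom(W_k,\R)$ we let $|\alpha|$ and $\|\alpha\|$ be the maxima of $|\alpha(b)|$ and $\|\alpha(b)\|$ over the standard basis, where $\|\cdot\|$ is the distance to the nearest integer. If $u$ is a form, then $\alpha u$ denotes the functional $y\mapsto\alpha(uy)$. Monomials are ordered lexicographically. Let $\Phi$ be the symmetric $d$-linear form with $\Phi(\B x,\dots,\B x)=d!F(\B x)$, and write
\[
\Phi(\B h_1,\dots,\B h_d)=\sum_{i=1}^sB_i(\B h_1,\dots,\B h_{d-1})h_{d,i}.
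\]

We use two consequences of the box principle. The \emph{density} of a set of integer points in $[-R,R]^\ell$, where $R\ge1$, is its cardinality divided by $R^\ell$.
\begin{enumerate}[(B1)]
\item Let $\theta$ be a homomorphism from $\Z^\ell$ to a torus. The number of $\B h$ in a box of side $O(R)$ for which $\theta(\B h)$ lies in a given cube of side $O(\xi)$ is $\ll\#\{|\B h|\le R:\|\theta(\B h)\|\le\xi\}$.
\item If $\C A$ and $\C A'$ have densities $\sigma$ and $\sigma'$, then $\C A-\C A$ has density $\gg\sigma$ on each coordinate subspace, and $(\C A-\C A)\cap(\C A'-\C A')$ has density $\gg\sigma\sigma'$.
\end{enumerate}
Both follow by taking differences within a most popular cell, fibre or intersection of translates.

\medskip
We first explain how the corollaries follow from the theorems. If $F$ is positive definite, any solution of \eqref{rep} has $|\B x(\B t)|^d\ll|\psi|$ on the unit sphere, whence $|\B x|\ll|\psi|^{1/d}$. Corollary~\ref{cor:def} is therefore the case of Theorem~\ref{thm:rep} in which $P=|\psi|^{1/d}$ and $w=1$ on a large box.

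For Corollary~\ref{cor:R} we need three facts about smooth projective rationally connected varieties of dimension at least $3$. They apply to $X$ since it is Fano.
\begin{enumerate}[(R1)]
\item Over a local field, finitely many $R$-equivalent points lie on a smooth rational curve along which the tangent bundle is ample \cite[Theorem 23]{K04}.
\item Over a local field, the $R$-equivalence classes are open and finite in number, and over $\R$ they are the connected components \cite[Corollaries 1.5 and 1.7]{K99}.
\item Over a number field, $R$-equivalence is trivial on $X(K_v)$ for almost all $v$ \cite[Corollary 9]{KS}.
\end{enumerate}
Suppose that $a_1,\dots,a_l\in X(K)$ are $R$-equivalent everywhere locally, and choose distinct $\tau_1,\dots,\tau_l\in K$. For each $v$ there is a non-constant map from $\P^1$ to the curve in (R1) that sends every $\tau_i$ to $a_i$, and the resulting map to $X$ is very free. Theorem~\ref{thm:int} then gives a curve over $K$ through the $a_i$. The converse is trivial. In particular the map in Corollary~\ref{cor:R} is injective. Its target is finite by (R2) and (R3). It is surjective by the same facts, because $X$ satisfies the Hasse principle and weak approximation \cite{skinner,FM}.

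Finally, by \cite{brauer,birch2}, any $2d$ forms of degree at most $d$ over a $p$-adic field have a common non-trivial zero once $s$ is large in terms of $d$. Any two points of $X(K_v)$ are then joined by at most two lines in $X$ when $v$ is finite, and the last assertion of the corollary follows.

\medskip
We now define the height, allowing any $e\ge0$. Let $T\ge1$ and $\alpha\in\Hom(W_{de},\R)$. We give the lattice $W_{(d-1)e}\times\Hom(W_e,\Z)$ the norm
\[
|(u,z)|_\alpha=\max\{|u|,\;T^2|\alpha u-z|\}.
\]
Let $E(R)$ be the real span of the lattice vectors of norm less than $R$, and let $J(R)$ be its projection to $W_{(d-1)e}\otimes\R$. Put $\ell=nr_{(d-1)e}$ and
\[
\rho(R)=\ell-\dim J(R),\qquad \kappa(R)=\dim E(R)-\dim J(R).
\]
For $1\le i\le\ell$ let $\mu_i=\inf\{R:\dim J(R)\ge i\}$. Then $\mu_i\ge1$, and there are lattice vectors $(u_i,z_i)$ of norm at most $\mu_i$ with $u_1,\dots,u_\ell$ linearly independent. We set
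\begin{equation}\label{mass}
\F m(R)=\int_1^R\rho(x)\frac{\D x}{x}=\sum_{i=1}^\ell\log\min(\mu_i,R),\qquad M_T(\alpha)=\exp\F m(T).
\end{equation}
These quantities depend only on $\alpha$ modulo $1$.

\begin{lem}\label{lem:height}
Write $M=M_T(\alpha)$.
\begin{enumerate}[(i)]
\item If $M<T$, there is a positive integer $q\ll M$ with $\|q\alpha\|\ll MT^{-2}$.
\item For $1\le R\le T^2$, the set of $u\in W_{(d-1)e}$ with $|u|\le R$ and $\|\alpha u\|\le RT^{-2}$ has density $\gg M^{-2}$. For $R\le T$ it has density $\gg M^{-1}$.
\item For $1\le R\le T$ one has $\kappa(R)\log T\le\F m(R)+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) we have $M=\mu_1\cdots\mu_\ell$. Take $q=|\det(u_1,\dots,u_\ell)|$. By Cramer's rule, each standard basis vector $b$ satisfies $qb=\sum c_iu_i$ with integers $c_i\ll M/\mu_i$. Hence $\|q\alpha b\|\ll MT^{-2}$, as required.

The set in (ii) contains the sums $\sum c_iu_i$ with $|c_i|\le R/(\ell\mu_i)$. Its density is therefore $\gg\prod\min(\mu_i,R)^{-1}$, which gives both bounds.

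For (iii), put $j=\dim J(R)$ and $\kappa=\kappa(R)$. Complete $(u_1,z_1),\dots,(u_j,z_j)$ to a basis of $E(R)$ by $\kappa$ lattice vectors of norm less than $R$. Choose $j$ coordinates of $u$ that are independent on $J(R)$, and $\kappa$ coordinates of $z$ that complete them to a coordinate system on $E(R)$. The determinant of our basis in these coordinates is a non-zero integer. It is unchanged if $z$ is replaced by $z-\alpha u$, because on $J(R)$ the map $u\mapsto\alpha u$ is a linear function of the chosen $j$ coordinates. Thus
\[
1\ll\mu_1\cdots\mu_j\,R^\kappa T^{-2\kappa}\le T^{-\kappa}\exp\F m(R).\qedhere
\]
\end{proof}

\section{A Weyl inequality across all scales}

In this section $F$ is non-singular. We consider normalised sums
\[
S=(P_1\cdots P_\nu)^{-1}\sum_{\B x\in\Z^\nu}w(x_1/P_1,\dots,x_\nu/P_\nu)\,\ee(f(\B x)),
\]
where $w$ is a fixed smooth weight of compact support and $f$ is a real polynomial of degree at most $d$. Let $1\le L_1\le\dots\le L_d$, put $T^2=L_1\cdots L_d$, and assume that $L_1\ge T^{1/d}$. We say that $S$ is \emph{of type} $(\alpha;L_1,\dots,L_d)$ if there are fixed homomorphisms $A_l:W_e^s\to\Z^\nu$ with the following two properties. The image of $A_l$ involves only coordinates with $P_i\ge L_l$, and
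\[
\Delta_{A_1\B h_1}\cdots\Delta_{A_d\B h_d}f=\alpha(\Phi(\B h_1,\dots,\B h_d)),
\]
where $\Delta_{\B v}f(\B x)=f(\B x+\B v)-f(\B x)$. Our estimates are trivial for bounded $T$, so we assume that $T>2$.

Let $D=snr_e$ be the rank of $W_e^s$. Define $\C Z(H_1,\dots,H_{d-1})$ to be the set of $\B h=(\B h_1,\dots,\B h_{d-1})\in(W_e^s)^{d-1}$ with
\[
|\B h_l|\le H_l\quad(1\le l<d),\qquad \|\alpha B_i(\B h)\|\le H_1\cdots H_{d-1}T^{-2}\quad(1\le i\le s),
\]
and put $N(H)=\#\C Z(H,\dots,H)$. The first step is classical.

\begin{lem}\label{lem:diff}
If $S$ is of type $(\alpha;L_1,\dots,L_d)$ and $1\le H\le L_1$, then
\[
|S|^{2^{d-1}}\ll H^{-(d-1)D}N(H).
\]
\end{lem}

\begin{proof}
Average over shifts by $A_l\B h_l$ and apply Cauchy's inequality, for $l=1,\dots,d-1$ in turn. This bounds $|S|^{2^{d-1}}$ by the mean, over $|\B h_l|\le L_l$, of the moduli of sums with uniformly smooth weights and linear phases. Such a phase increases by $\alpha(\Phi(\B h,\B y))$ under a shift by $A_d\B y$. By repeated partial summation the corresponding sum is $\ll(1+L_d\max_i\|\alpha B_i(\B h)\|)^{-D-1}$. On applying (B1) to the variable $\B h_1$, we find that
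\[
|S|^{2^{d-1}}\ll(L_1\cdots L_{d-1})^{-D}\,\#\C Z(L_1,\dots,L_{d-1}).
\]
Davenport's shrinking lemma \cite[Lemma 12.6]{dav} states that, for a real symmetric $D\times D$ matrix $\Gamma$ and $1\le H\le L\le Y$,
\[
\#\{|\B y|\le L:\|\Gamma\B y\|\le 1/Y\}\ll(L/H)^D\,\#\{|\B y|\le H:\|\Gamma\B y\|\le H/(LY)\}.
\]
We apply it to each $\B h_l$ in turn. This is legitimate since $Y\ge L_d$ at every stage.
\end{proof}

The points counted by $N(H)$ satisfy $B_i(\B h)\in J(R)$ for some $R\ll H^{d-1}$. The next lemma shows that every dimension missing from $J(R)$ imposes many conditions on $\B h$.

\begin{lem}\label{lem:codim}
Let $J\subset W_{(d-1)e}\otimes\mathbb C$ be any subspace of codimension $\rho$. Then the variety
\[
V=\{\B h\in(W_e^s\otimes\mathbb C)^{d-1}:B_i(\B h)\in J\ \ (1\le i\le s)\}
\]
has codimension at least $s\rho/(d-1)^{m-1}$.
\end{lem}

\begin{proof}
The space $W_k\otimes\mathbb C$ is a product of spaces of complex forms, indexed by the embeddings $\sigma:K\to\mathbb C$. On the factor $\sigma$ the form $F$ acts through its non-singular conjugate $F^\sigma$. Order the basis elements $(\sigma,\B t^\nu)$ first by $\sigma$ and then by the monomial. Exactly $\rho$ of them are not the leading term of any element of $J$. Call these \emph{gaps}, and let $\rho_\sigma$ be the number of gaps in the factor $\sigma$.

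Exponent vectors of total degree $(d-1)e$ lie in at most $(d-1)^{m-1}$ classes modulo $d-1$. Hence for each $\sigma$ there is a vector $\omega$, and a set $G_\sigma$ of at least $\rho_\sigma/(d-1)^{m-1}$ exponent vectors, such that $(\sigma,\B t^{(d-1)\mu+\omega})$ is a gap for every $\mu\in G_\sigma$. The total degree of $\omega$ is divisible by $d-1$, so $\omega=\omega_1+\dots+\omega_{d-1}$ with non-negative $\omega_l$ of equal total degree. Let $U$ be the linear space of those $\B h$ whose $\sigma$-components have the shape
\[
\B h_l^\sigma=\B t^{\omega_l}\B y^\sigma,\qquad \B y^\sigma=\sum_{\mu\in G_\sigma}\B y_{\sigma,\mu}\B t^\mu,\qquad \B y_{\sigma,\mu}\in\mathbb C^s.
\]
Then $\dim U\ge s\rho/(d-1)^{m-1}$, and on $U$ one has $B_i(\B h)^\sigma=(d-1)!\,\B t^\omega\,\partial_iF^\sigma(\B y^\sigma)$.

Given $\B h\in U\setminus\{0\}$, let $(\sigma,\mu)$ be maximal with $\B y_{\sigma,\mu}\neq0$, and choose $i$ with $\partial_iF^\sigma(\B y_{\sigma,\mu})\ne0$. The leading term of $B_i(\B h)$ is then a gap, so $\B h\notin V$. Thus the cone $V$ meets $U$ only at the origin, and its codimension is at least $\dim U$.
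\end{proof}

Applying this at a single scale would lose a factor of order $\log\ell$, since the integral in \eqref{mass} may be spread over many scales. We therefore need a shrinking lemma that takes account of $V$. Fix a constant $C_0>1$ such that $|B_i(\B h)|<C_0H^{d-1}$ whenever $|\B h|\le H$.

\begin{lem}\label{lem:shrink}
Let $1\le H'\le H\le T^{1/d}$ and $R=C_0H^{d-1}$. Then
\[
\frac{N(H)}{H^{(d-1)D}}\ll\Big(\frac{H'}{H}\Big)^{s\rho(R)/(d-1)^{m-1}-(d-1)s\kappa(R)}\frac{N(H')}{{H'}^{(d-1)D}}.
\]
\end{lem}

\begin{proof}
Let $V$ be the variety attached to $J(R)\otimes\mathbb C$. It contains $\C Z(H,\dots,H)$. We stratify it by fibre dimensions. Put $V_1=V$. Given a constructible set $V_j$ of tuples $(\B h_j,\dots,\B h_{d-1})$ and an integer $k_j\ge0$, let $V_{j+1}$ be the set of $(\B h_{j+1},\dots,\B h_{d-1})$ over which the fibre of $V_j$ has dimension exactly $k_j$. At the last step we put $k_{d-1}=\dim V_{d-1}$.

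For each point of $V$ there is a sequence $(k_j)$ such that $(\B h_j,\dots,\B h_{d-1})\in V_j$ for all $j$, and then $\sum k_j\le\dim V$. There are $O(1)$ sequences, so we may fix one. By Chevalley's theorem, applied to the family of all subspaces $J$, the sets $V_j$ are described by boundedly many polynomials of bounded degree.

Let $N_j$ be the number of points of $\C Z(H',\dots,H',H,\dots,H)$, with $j$ entries equal to $H'$, that satisfy $(\B h_l,\dots,\B h_{d-1})\in V_l$ for all $l>j$. We claim that
\begin{equation}\label{step}
N_{j-1}\ll(H/H')^{k_j+s\kappa(R)}N_j\qquad(1\le j<d).
\end{equation}
Since $N_{d-1}=N(H')$, the lemma follows from \eqref{step} and Lemma~\ref{lem:codim}.

To prove the claim, fix all the $\B h_l$ with $l\neq j$, and put $G={H'}^{j-1}H^{d-1-j}$. On the lattice of pairs $(\B h_j,\B z)\in W_e^s\times\Hom(W_e,\Z)^s$ consider the norm
\[
\max\big\{|\B h_j|,\;T^2G^{-1}\max_i|\alpha B_i(\B h)-z_i|\big\}.
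\]
As $GHT^{-2}<1/2$, a vector of norm at most $H$ is determined by $\B h_j$. We have to compare the vectors of norm at most $H$ for which $\B h_j$ lies in a set of dimension $k_j$ with all vectors of norm at most $H'$.

Let $E'$ be the span of the vectors of norm at most $H$. These vectors satisfy $(B_i(\B h),z_i)\in E(R)$ for every $i$, and by linearity so do all elements of $E'$. Hence the kernel of the projection from $E'$ to the coordinate $\B h_j$ has dimension at most $s\kappa(R)$. The vectors to be counted therefore lie in a constructible subset of $E'\otimes\mathbb C$ of bounded complexity and dimension at most $k=k_j+s\kappa(R)$.

Let $\lambda_i\le H$ be the successive minima of the lattice in $E'$. In a reduced basis, a vector of norm at most $H$ has coordinates $O(H/\lambda_i)$. Slicing by coordinate hyperplanes and using induction on the dimension, we see that the number of such vectors in our subset is
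\[
\ll\max_{\#I\le k}\prod_{i\in I}\frac{H}{\lambda_i}\le\Big(\frac H{H'}\Big)^{k}\prod_i\max\Big(1,\frac{H'}{\lambda_i}\Big).
\]
The last product has the order of the number of lattice vectors of norm at most $H'$. Summing over the fixed variables gives \eqref{step}.
\end{proof}

The term $\kappa(R)$ is a real loss, but Lemma~\ref{lem:height}(iii) shows that it is affordable if we begin at a small enough scale.

\begin{lem}\label{lem:weyl}
If $S$ is of type $(\alpha;L_1,\dots,L_d)$, then
\[
|S|\ll M_T(\alpha)^{-s/(2^{d+1}(d-1)^{2m})}.
\]
\end{lem}

\begin{proof}
Put $\eta=1/(2(d-1)^m)$, $R_0=T^\eta$ and $H_0=R_0^{1/(d-1)}$, so that $H_0\le T^{1/d}$. The space $E(C_0H^{d-1})$ is a non-decreasing, left-continuous function of $H$ with $O(1)$ jumps. Apply Lemma~\ref{lem:diff} with $H=H_0$, and then Lemma~\ref{lem:shrink} between consecutive jumps. Since $N(1)\ll1$, we obtain
\[
|S|^{2^{d-1}}\ll\exp\Big(-s\int_1^{R_0}\big(2\eta\rho(R)-\kappa(R)\big)\frac{\D R}{R}\Big).
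\]
Here the change of variables $R=C_0H^{d-1}$ has shifted the range of integration by a bounded factor, which affects only the implied constant. By Lemma~\ref{lem:height}(iii),
\[
\int_1^{R_0}\kappa(R)\frac{\D R}{R}\le\frac{\log R_0}{\log T}\big(\F m(R_0)+O(1)\big)=\eta\,\F m(R_0)+O(1).
\]
Moreover $\F m(R_0)\ge\eta\,\F m(T)$ by \eqref{mass}. Hence $|S|^{2^{d-1}}\ll M_T(\alpha)^{-s\eta^2}$.
\end{proof}

\section{Implementation of the circle method}

Our next task is to show that functionals of small height are rare. We need the estimate
\begin{equation}\label{quadric}
\#\{\B a,\B b\in\oo^3:|\B a|,|\B b|\le Y,\ a_1b_1+a_2b_2+a_3b_3=0\}\ll Y^{4n}\qquad(Y\ge1),
\end{equation}
which is contained in the asymptotic formula of \cite{skinner,FM} for a non-singular quadratic form in six variables.

\begin{lem}\label{lem:cover}
For $M\ge1$, the set of $\alpha\in\Hom(W_{de},\R/\Z)$ with $M_T(\alpha)\le M$ can be covered by $O(M^{3(d^{m-1}+2^{m-1})+\eps})$ cubes of side $T^{-2}$.
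\end{lem}

\begin{proof}
Let $c_0>0$ be a small constant, and put
\begin{align*}
\C A(\alpha)&=\{u\in W_{(d-1)e}:|u|\le c_0T,\ \|\alpha u\|\le c_0/T\},\\
\C A'(\alpha)&=\{y\in W_e:|y|\le c_0T,\ \|\alpha y\|\le c_0/T\}.
\end{align*}
By Lemma~\ref{lem:height}(ii) and (B1), the set $\C A(\alpha)$ has density $\gg1/M$. So does $\C A'(\alpha)$. To see this, let $\phi(\B v)=\prod_i\max(0,1-|v_i|/\lceil4T\rceil)$ be the Fej\'er weight, whose Fourier series $\hat\phi$ is non-negative, and consider
\[
\sum_{u,y}\phi(u)\phi(y)\,\ee(\alpha(uy)).
\]
Summing first over $y$ shows that this is $\gg T^{nr_e}\#\C A(\alpha)$. Summing first over $u$, and using (B1) and the decay of $\hat\phi$, shows that it is $\ll T^\ell\#\C A'(\alpha)$.

For a monomial $\B t^\nu$ of degree $(d-1)e$, let $\C L_\nu(\alpha)\subset\oo$ be the set of coefficients of $\B t^\nu$ in those elements of $\C A(\alpha)-\C A(\alpha)$ that involve no larger monomial. Define $\C L'_\mu(\alpha)$ in the same way from $\C A'(\alpha)$. Put $\sigma_\nu=T^{-n}\#\C L_\nu$ and $\sigma'_\mu=T^{-n}\#\C L'_\mu$, so that $\sigma_\nu,\sigma'_\mu\ll1$. Choosing the coefficients of an element of $\C A$ from the top down gives $\#\C A\le\prod_\nu\#\C L_\nu$, and similarly for $\C A'$. Hence
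\begin{equation}\label{prod}
\prod_\nu\sigma_\nu\gg1/M,\qquad\prod_\mu\sigma'_\mu\gg1/M.
\end{equation}
We divide the $\alpha$ into $O(M^\eps)$ classes by fixing the dyadic size of every $\sigma_\nu$ and $\sigma'_\mu$, and we work within one class.

We split each exponent vector $\lambda$ of degree $de$ as $\nu(\lambda)+\mu(\lambda)$, where the partial sums of $\mu(\lambda)$ are $\lfloor(\lambda_1+\dots+\lambda_i)/d\rfloor$. Both summands are non-negative, of degrees $(d-1)e$ and $e$ respectively. Each $\mu$ arises at most $d^{m-1}$ times, and each $\nu$ at most $2^{m-1}$ times.

Let $\alpha_\lambda\in\Hom(\oo,\R/\Z)$ be the restriction of $\alpha$ to $\oo\B t^\lambda$, and divide this torus into equal cubes of side between $c_0T^{-2}/2$ and $c_0T^{-2}$. Suppose that the cubes containing $\alpha_{\lambda'}$ have been specified for all $\lambda'<\lambda$. We claim that there are only
\begin{equation}\label{choices}
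O\big((\sigma_{\nu(\lambda)}\sigma'_{\mu(\lambda)})^{-3}\big)
\end{equation}
possibilities for the cube containing $\alpha_\lambda$. The lemma follows on multiplying these bounds and using \eqref{prod}.

Write $\nu=\nu(\lambda)$ and $\mu=\mu(\lambda)$. Fix one $\alpha'$ in the class that lies in the specified cubes, and let $\alpha$ be any other. Take $a\in\C L_\nu(\alpha)$ and $b\in\C L'_\mu(\alpha')$, and let $u$ and $y$ be forms from which they arise. Then $\|\alpha(uy)\|$ and $\|\alpha'(uy)\|$ are both $O(c_0^2)$. Moreover $uy$ is the sum of $ab\,\B t^\lambda$ and of lower terms with coefficients $O(c_0^2T^2)$, and on these terms $\alpha-\alpha'$ is $O(c_0^3)$ modulo $1$. If $c_0$ is small, it follows that $\|\gamma(ab)\|\le1/5$ for all such $a$ and $b$, whenever $\gamma+\alpha'_\lambda$ lies in the same cube as $\alpha_\lambda$.

Abbreviate $\C L=\C L_\nu(\alpha)$ and $\C L'=\C L'_\mu(\alpha')$. For such $\gamma$, Cauchy's inequality gives
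\[
\#\C L\,(\#\C L')^2\ll\sum_{a\in\oo}\phi(a)\Big|\sum_{b\in\C L'}\ee(\gamma(ab))\Big|^2=\sum_{b,b'\in\C L'}\hat\phi(\gamma(b-b'))\ll\#\C L'\cdot G(\gamma),
\]
where
\[
G(\gamma)=\sum_{b\in\oo}\phi(b)\hat\phi(\gamma b)=\sum_{a,b\in\oo}\phi(a)\phi(b)\,\ee(\gamma(ab))\ge0.
\]
Thus $G(\gamma)\gg\sigma_\nu\sigma'_\mu T^{2n}$ throughout a translate, by the fixed vector $-\alpha'_\lambda$, of every possible cube. By \eqref{quadric} we have $\int G^3\ll T^{4n}$. The possible cubes therefore have total measure $O((\sigma_\nu\sigma'_\mu)^{-3}T^{-2n})$, which proves \eqref{choices}.
\end{proof}

We arrange the major arc analysis so that it serves for both theorems. Let $\B f=(f_1,\dots,f_r)$ be a system of integer polynomials in $\nu$ variables. Let $a_1,\dots,a_\nu$ and $b_1,\dots,b_r$ be positive integers with sums $a$ and $b$. For $P$ in an unbounded set, let $\B f^{(P)}$ be a system of integer polynomials with
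\[
f_j^{(P)}(P^{a_1}\xi_1,\dots,P^{a_\nu}\xi_\nu)=P^{b_j}f_j(\xi_1,\dots,\xi_\nu).
\]
Assume that, for every $q$, one has $\B f^{(P)}\equiv\B f\pmod q$ for all large $P$. For a fixed weight $w\ge0$ as before, put
\begin{gather*}
S(\alpha)=P^{-a}\sum_{\B x\in\Z^\nu}w(P^{-a_1}x_1,\dots,P^{-a_\nu}x_\nu)\,\ee(\alpha\cdot\B f^{(P)}(\B x)),\\
A_q(\B k)=q^{-\nu}\sum_{\B x\bmod q}\ee(\B k\cdot\B f(\B x)/q),\qquad v(\gamma)=\int w(\xi)\,\ee(\gamma\cdot\B f(\xi))\D\xi .
\end{gather*}
Let $\F M(Q)$ be the set of $\alpha\in(\R/\Z)^r$ for which some $q\le Q$ satisfies $\|q\alpha_j\|\le QP^{-b_j}$ for all $j$. We shall verify the following hypotheses, with constants $\theta<1$ and $C,\delta>0$.
\begin{enumerate}[(H1)]
\item For $0<\lambda\le1$ one has $\vol\{\alpha:|S(\alpha)|\ge\lambda\}\ll\lambda^{-\theta}P^{-b}$.
\item If $P^{-\delta}\le\lambda\le1$ and $|S(\alpha)|\ge\lambda$, then $\alpha\in\F M(C\lambda^{-C})$.
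\end{enumerate}
With $\sum^*$ denoting a sum over $\B k\bmod q$ with $(\B k,q)=1$, write
\[
\F S(\B c)=\sum_{q\ge1}\sideset{}{^*}\sum_{\B k}A_q(\B k)\,\ee(-\B k\cdot\B c/q),\qquad\F J(\B c)=\int v(\gamma)\,\ee(-\gamma\cdot\B c)\D\gamma .
\]

\begin{lem}\label{lem:major}
Assume \textup{(H1)} and \textup{(H2)}. Then for some $\delta>0$ and all $Q\ge1$,
\begin{equation}\label{tails}
\sum_{q>Q}\sideset{}{^*}\sum_{\B k}|A_q(\B k)|+\int_{|\gamma|>Q}|v(\gamma)|\D\gamma\ll Q^{-\delta}.
\end{equation}
The weighted number of solutions of $\B f^{(P)}(\B x)=\B 0$ is $P^{a-b}(\F S(\B 0)\F J(\B 0)+o(1))$. If $\B f^{(P)}=\B f$ for all $P$, then the weighted number of solutions of $\B f(\B x)=\B c$ is
\[
P^{a-b}\big(\F S(\B c)\,\F J(P^{-b_1}c_1,\dots,P^{-b_r}c_r)+O(P^{-\delta})\big),
\]
uniformly in $\B c\in\Z^r$.
\end{lem}

\begin{proof}
Let $Q$ be at most a small power of $P$. By (H2) we have $S(\alpha)\ll Q^{-1/C}$ outside $\F M(Q)$. Summing (H1) over dyadic values of $\lambda$ gives
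\begin{equation}\label{minor}
\int_{\alpha\notin\F M(Q)}|S(\alpha)|\D\alpha\ll Q^{-\delta}P^{-b}.
\end{equation}
The set $\F M(Q)$ has measure $O(Q^{r+1}P^{-b})$. It is the disjoint union of the arcs $\alpha_j=k_j/q+P^{-b_j}\gamma_j$ with $q\le Q$, $(\B k,q)=1$ and $q|\gamma|\le Q$. If $\B f^{(P)}\equiv\B f\pmod q$, then splitting into residue classes and comparing sums with integrals gives
\begin{equation}\label{approx}
S(\alpha)=A_q(\B k)v(\gamma)+O(Q/P)
\end{equation}
on such an arc.

Restrict the integral \eqref{minor} to $\F M(Q')$, where $Q'>Q$ is fixed. Let first $P$ and then $Q'$ tend to infinity. This shows that
\[
\sum_{q\ge1}\sideset{}{^*}\sum_{\B k}|A_q(\B k)|\int_{\max(q,\,q|\gamma|)>Q}|v(\gamma)|\D\gamma\ll Q^{-\delta}.
\]
Since $A_1=1$ and $v$ is continuous with $v(0)>0$, we deduce \eqref{tails}. Both asymptotic formulae now follow from \eqref{tails}, \eqref{minor} and \eqref{approx}. For the first we let $P$ and then $Q$ tend to infinity, and for the second we take $Q$ to be a small power of $P$.
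\end{proof}

The bound \eqref{tails} has the usual consequences. The singular series is the absolutely convergent product of the $p$-adic densities $\chi_p$. The number of solutions modulo $p^l$ is $p^{l(\nu-r)}(1+O(p^{-\delta}))$ for every $l\ge1$. By Hensel's lemma, $\chi_p>0$ when there is a non-singular solution over $\Z_p$. By Fourier inversion, $\F J$ is the continuous density of the image of $w(\xi)\D\xi$ under $\B f$. By the implicit function theorem it is positive at the image of any non-singular point at which $w>0$.

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $\B f^{(P)}=\B f$ be the system of coordinates of $F(\B x)\in W_{de}$, with all $a_i=1$ and all $b_j=d$. By Bertini's theorem there is an $\oo$-linear map $A:\oo^{s'}\to\oo^s$, where $s'=s-\dim\sing F$, such that $F\circ A$ is non-singular. With respect to this form, $S(\alpha)$ is of type $(\alpha;P,\dots,P)$, and $T=P^{d/2}$. As $s'\ge2^{d+4}d^{3m-1}$, Lemma~\ref{lem:weyl} yields
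\[
S(\alpha)\ll M_T(\alpha)^{-8d^{m-1}}.
\]
The exponent in Lemma~\ref{lem:cover} is at most $6d^{m-1}+\eps$, so (H1) holds with $\theta=3/4+\eps$. Lemma~\ref{lem:height}(i) gives (H2). The theorem follows from Lemma~\ref{lem:major}.
\end{proof}

\section{Rational curves with prescribed values}\label{sec:int}

It remains to prove Theorem~\ref{thm:int}. Let $F$ be an integral equation for $X$. We take $m=2$ and dehomogenise, so that $W_k$ consists of the polynomials of degree at most $k$ in $\oo[t]$. After a change of coordinate, $Z$ is the spectrum of $A=K[t]/(g)$, where $g\in\oo[t]$ is monic of degree $N\ge1$. The morphism $\varphi$ is given by a vector $\B a\in W_{N-1}^s$ which is unimodular over $A$ and satisfies $F(\B a)\equiv0\pmod g$.

Let $L\supset K$ be a field and $\B b\in(A\otimes_KL)^s$. A \emph{curve of type} $(e,\B b)$ over $L$ is a vector $\B x\in L[t]^s$ of degree at most $e$ with $F(\B x)=0$ and $\B x\equiv\B b\pmod g$, whose homogenisation of degree $e$ has no base point. We call it \emph{regular} if $e\ge N$ and the map
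\begin{equation}\label{regular}
L[t]_{\le e-N}^s\to L[t]_{\le de-N},\qquad\B v\mapsto\B v\cdot\nabla F(\B x),
\end{equation}
is surjective. This says that $\B x$ is a non-singular solution of $F(\B x)=0$ on the affine space $\B x\equiv\B b\pmod g$. Note that surjectivity of \eqref{regular} by itself excludes base points.

\begin{lem}\label{lem:covers}
Let $\B x$ be a curve of type $(e_1,\B b)$ over $L$ that is regular or very free. For every $l\ge N$ and every unit $\gamma$ of $A\otimes_KL$ there is a regular curve of type $(le_1,\gamma^{e_1}\B b)$ over $L$, which is very free if $\B x$ is.
\end{lem}

\begin{proof}
Let $\C E$ be the kernel of the surjection $\nabla F(\B x):\C O(e_1)^s\to\C O(de_1)$ on $\P^1$. When $e_1\ge N$, regularity is equivalent to $H^1(\C E(-N))=0$, which means that every summand of $\C E$ has degree at least $N-1$.

If $\B x$ is very free, then every summand has positive degree. Otherwise there is a non-zero map $\pi:\C E\to\C O$. The two partial derivatives of the homogenised vector $\B x$ are sections of $\C E(-1)$, so $\pi$ annihilates them. By Euler's identity it annihilates $\B x$. Then $\pi$ factors through the ample bundle $\C E/\C O\B x=\B x^*T_X$, which is impossible.

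Now choose coprime polynomials $\phi_0\equiv\gamma$ and $\phi_1\equiv\gamma t\pmod g$ with $\deg\phi_0=l$ and $\deg\phi_1\le l$. The vector $\phi_0^{e_1}\B x(\phi_1/\phi_0)$ is a curve of type $(le_1,\gamma^{e_1}\B b)$. Its bundle is the pull-back of $\C E$ under a map of degree $l$, so in either case its summands have degree at least $N-1$. Pull-back also preserves ampleness.
\end{proof}

Prescribing $\B x$ modulo $g$ turns some of our equations into equations of degree less than $d$, and these may have very small rank. Each of them, however, contains a variable linearly. We scale the $g$-adic digits of $\B x$ so that these variables are large enough to be useful.

Put $k=d-1$. Suppose that $e'=e-kN\ge2N$, and let $\varpi$ be a polynomial of degree less than $N$. Our variables are $\B y_1,\dots,\B y_{k-1}\in W_{N-1}^s$ and $\B y_k\in W_{e'}^s$, and we put $\B y_0=\B a$. With an indeterminate $\tau$, write
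\[
\B y=\sum_{i=0}^k\B y_i\tau^i,\qquad\B x=\sum_{i=0}^k\varpi^{k-i}g^i\B y_i .
\]
A polynomial $G=\sum_{j=0}^{dk}G_j\tau^j$ with coefficients in $\oo[t]$ is \emph{reduced} as follows. For $j=0,1,\dots,dk-1$ in turn, divide $G_j$ by $g$, keep the remainder, and add $\varpi$ times the quotient to $G_{j+1}$. This does not change $\sum_j\varpi^{dk-j}g^jG_j$. Let $\sum f_j\tau^j$ be the reduction of $F(\B y)$. Then $f_0=0$ and
\[
F(\B x)=\sum_{j=1}^{dk}\varpi^{dk-j}g^jf_j,\qquad f_j\in W_{N-1}\ \ (j<dk),\qquad f_{dk}\in W_{de'} .
\]
The last assertion holds because all the quotients have degree less than $(d-1)e'$.

The coordinates of $f_1,\dots,f_{dk}$ form a system $\B f(\B y;\varpi)$ of integer polynomials in the coordinates of the $\B y_i$ and of $\varpi$. If $\B y_i$ has weight $i$ and $\varpi$ has weight $1$, then $f_j$ is homogeneous of weight $j$. When $\varpi$ is coprime to $g$, the map $\B y\mapsto\B x$ is an affine isomorphism onto the vectors $\B x\equiv\varpi^k\B a\pmod g$ of degree at most $e$. Likewise $(f_j)\mapsto\sum\varpi^{dk-j}g^jf_j$ is a linear isomorphism onto the multiples of $g$ of degree at most $de$. (Both maps are injective between spaces of equal dimension over a field.) Non-singular zeros of $\B f(\,\cdot\,;\varpi)$ therefore correspond to regular curves of type $(e,\varpi^k\B a)$.

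For the analytic argument, $\varpi$ is a rational integer with $|\varpi|\le P$. Let $S(\alpha)$ be the exponential sum of $\B f(\,\cdot\,;\varpi)$, with $\B y_i$ of size $P^i$. Here $\alpha=(\alpha_1,\dots,\alpha_{dk})$, where $\alpha_j$ is a functional on the lattice containing $f_j$. Put $\alpha_0=0$, and let $\beta_{dk}$ be the extension of $\alpha_{dk}$ to $\oo[t]$ that vanishes on the standard basis vectors of higher degree. Define functionals $\beta_j$ on $\oo[t]$ by
\[
\beta_j(u_0+gu_1)=\alpha_j(u_0)+\varpi\beta_{j+1}(u_1)\qquad(\deg u_0<N,\ 0\le j<dk).
\]
Then $\beta(G)=\sum_j\beta_j(G_j)$ vanishes on all multiples of $g-\varpi\tau$ by polynomials of degree less than $dk$ in $\tau$. In particular, the phase of $S(\alpha)$ is $\beta(F(\B y))$.

For $0\le j<d$ let $\F B_j(R)$ be the set of $h\in W_{N-1}$ with $|h|\le R$ and
\[
\|\beta_l(hb)\|\le RP^{-l}\qquad(j<l\le dk).
\]
Here $b$ runs over the standard basis of $W_{N-1}$ when $l<dk$, and over that of $W_{de'-N+1}$ when $l=dk$. Since $X$ is smooth, $\nabla F(\B a)$ is unimodular over $A$. Hence there is a positive integer $c$ such that, for every basis vector $b$ of $W_{N-1}$, some $\B p_b\in W_{N-1}^s$ satisfies $\B p_b\cdot\nabla F(\B a)\equiv cb\pmod g$.

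\begin{lem}\label{lem:linear}
Suppose that $|S(\alpha)|\ge\lambda$, where $0<\lambda\le1$. Let $R\ge1$ and $1\le j<d$. If $h\in\F B_j(R)$, then $ch\in\F B_{j-1}(R')$ for some $R'\ll\lambda^{-\eps}R$.
\end{lem}

\begin{proof}
We must show that $\|\beta_j(chb)\|\ll\lambda^{-\eps}RP^{-j}$ for each basis vector $b$ of $W_{N-1}$. We may assume that $Y=P^j/R\ge1$. Consider the shifts $\B y\mapsto\B y+xh\B p_b\tau^j$, where $x$ is an integer with $|x|\le Y$. If $j=k$, this is a translation in the lattice of our variables. If $j<k$, we write $h\B p_b=\B v_0+g\B v_1$ with $\B v_0,\B v_1\in W_{N-1}^s$, and translate by $x(\B v_0\tau^j+\varpi\B v_1\tau^{j+1})$ instead. This has the same effect on the phase. In either case $\B y_i$ moves by $O(P^i|x|/Y)$.

For a polynomial $z$ we have $F(\B y+z\B p_b\tau^j)-F(\B y)=zG$, where $G$ is divisible by $\tau^j$. Let $\sum_{l\ge j}G_l\tau^l$ be the reduction of $G$. Then $G_j=cb$. Each $G_l$ is an integral polynomial of weight $l-j$ in $\B y$, $z$ and $\varpi$, when $z$ is given weight $j$. For $z\in W_{N-1}$ we have $G_l\in W_{N-1}$ if $l<dk$, and $\deg G_{dk}\le(d-1)e'+N-1\le de'-N+1$. Taking $z=xh$, we see that the shift changes the phase by
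\[
x\beta_j(chb)+x\sum_{l>j}\beta_l(hG_l).
\]
Since $h\in\F B_j(R)$, each functional $\beta_lh$ in the second sum may be replaced, modulo $1$, by one of norm at most $RP^{-l}$. For $|\B y_i|\ll P^i$ the second term then becomes a polynomial in $x/Y$ with bounded coefficients.

Now average $S(\alpha)$ over these shifts with a smooth weight in $x/Y$, and sum by parts in $x$. For every fixed $B$ we obtain
\[
\lambda\le|S(\alpha)|\ll(1+Y\|\beta_j(chb)\|)^{-B},
\]
and the assertion follows.
\end{proof}

\begin{lem}\label{lem:hyp}
If $s\ge2^{d+4}d^7$, then $S(\alpha)$ satisfies \textup{(H1)} and \textup{(H2)}, uniformly for integers $\varpi$ with $|\varpi|\le P$.
\end{lem}

\begin{proof}
Let $d\le j<dk$. Write $j=i_1+\dots+i_d$, where the $i_l$ are non-decreasing and differ by at most $1$, so that $1\le i_l\le k$. The $d$-fold difference of the phase along $\B h_1\tau^{i_1},\dots,\B h_d\tau^{i_d}$, with $\B h_l\in W_{N-1}^s$, is $\beta_j(\Phi(\B h_1,\dots,\B h_d))$. Thus $S(\alpha)$ is of type $(\beta_j|_{W_{d(N-1)}};P^{i_1},\dots,P^{i_d})$. Here $T=P^{j/2}$, and $P^{i_1}\ge T^{1/d}$ because $\lfloor j/d\rfloor\ge j/(2d)$. In the same way, with $W_{e'}$ in place of $W_{N-1}$, the sum is of type $(\alpha_{dk};P^k,\dots,P^k)$.

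Suppose that $|S(\alpha)|\ge\lambda$. By Lemma~\ref{lem:weyl}, these $(d-1)^2$ functionals all have height at most some
\[
M\ll\lambda^{-2^{d+1}d^4/s}.
\]
For $j<dk$, the functional $\alpha_j$ is the restriction of $\beta_j$ to $W_{N-1}$. Lemma~\ref{lem:cover} therefore confines each $\alpha_j$ with $j\ge d$ to $O(M^{3(d+2)+\eps})$ cubes of side $P^{-j}$.

Fix $\alpha_d,\dots,\alpha_{dk}$. This determines the sets $\F B_{d-1}(R)$, and we claim that
\begin{equation}\label{bohr}
\#\F B_{d-1}(R)\gg R^{nN}M^{-2d^2}\qquad(1\le R\le P^{d-1}).
\end{equation}
For $d\le l<dk$, apply Lemma~\ref{lem:height}(ii) to $\beta_l$ and restrict to the coordinate subspace $W_{N-1}$. By (B1) and (B2), the conditions with index $l$ hold on a set of density $\gg M^{-2}$. For $l=dk$ do the same with the $d$ subspaces $t^iW_{N-1}\subset W_{(d-1)e'}$, where $i=0,e',\dots,(d-2)e'$ or $i=(d-1)e'-N+1$. This accounts for all the conditions with index $dk$, because the spaces $t^iW_{e'}$ together span $W_{de'-N+1}$. We have fewer than $d^2$ sets in all, and \eqref{bohr} follows from (B1) and (B2).

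By repeated use of Lemma~\ref{lem:linear}, there is a number $\Lambda$ with $1\le\Lambda\ll\lambda^{-\eps}$ such that
\begin{equation}\label{descent}
c^{d-1}\F B_{d-1}(R)\subset\F B_0(\Lambda R)\qquad(R\ge1).
\end{equation}
Let $1\le j<d$ and take $R=P^j/(10\Lambda)$. If $R\ge1$, then $\|\alpha_j(c^{d-1}h)\|\le1/10$ for every $h\in\F B_{d-1}(R)$. By Parseval's identity and \eqref{bohr}, such $\alpha_j$ form a set of measure
\[
\ll1/\#\F B_{d-1}(R)\ll\lambda^{-\eps}M^{2d^2}P^{-jnN}.
\]
If $R<1$, the last bound is trivial. Since $3(d+2)(d-1)^2+2d^2(d-1)<5d^3$, we conclude that
\[
\vol\{\alpha:|S(\alpha)|\ge\lambda\}\ll\lambda^{-\eps}M^{5d^3}P^{-b}\ll\lambda^{-5/8-\eps}P^{-b}.
\]
This is (H1).

Finally, let $\lambda\ge P^{-\delta}$ with $\delta$ small. Then Lemma~\ref{lem:height}(i) applies to each of our $(d-1)^2$ functionals. The product $q$ of the resulting denominators lies in $\F B_{d-1}(R)$ for some $R\ll\lambda^{-C}$. By \eqref{descent} we have $\alpha\in\F M(\Lambda R)$, which gives (H2).
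\end{proof}

We shall use Lemma~\ref{lem:hyp} twice. The choice $\varpi=0$ supplies local curves at all large primes, with a degree that does not depend on how $\B a$ is scaled.

\begin{lem}\label{lem:large}
There are $e_0$ and $p_0$ with the following property. If $v$ lies above a prime $p>p_0$, and if $\mu\in A^\times$ and $l\ge N$, then there is a regular curve of type $(le_0,\mu\B a)$ over $K_v$.
\end{lem}

\begin{proof}
Choose $e=e_0\ge(k+2)N$ coprime to $k$. Lemma~\ref{lem:major} applies to the fixed system $\B f^{(P)}=\B f(\,\cdot\,;0)$. If this system has $r$ equations in $\nu$ variables, its zero scheme $\C Y$ therefore satisfies
\begin{equation}\label{counts}
\#\C Y(\Z/p^i\Z)=p^{i(\nu-r)}(1+O(p^{-\delta}))\qquad(i=1,2).
\end{equation}
For large $p$ every point of $\C Y(\mathbb F_p)$ lifts to $\C Y(\Z_p)$. To see this, stratify the reduced generic fibre of $\C Y$ into smooth pieces, spread out, and apply Hensel's lemma. A point at which the Jacobian has rank less than $r$ modulo $p$ thus has at least $p^{\nu-r+1}$ lifts modulo $p^2$. By \eqref{counts}, once $p$ exceeds some $p_0$ there must be a zero modulo $p$ at which the Jacobian has rank $r$.

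By Hensel's lemma, $\B f(\,\cdot\,;\varpi)$ then has a non-singular zero over $\Z_p$ for every $\varpi\in pW_{N-1}\otimes\Z_p$. Choose $k'$ with $kk'\equiv1\pmod{e_0}$, and let $\varpi$ represent $p^{e_0i}\mu^{k'}$ with $i$ large. We obtain a regular curve of type $(e_0,\varpi^k\B a)$ over $K_v$. As $\mu/\varpi^k$ is an $e_0$-th power in $A^\times$, Lemma~\ref{lem:covers} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Let $\Sigma$ consist of the archimedean places and the places above primes $p\le p_0$. For $v\in\Sigma$ the hypothesis gives a very free curve of type $(e_v,\mu_v\B a)$ over $K_v$, where $\mu_v$ is a unit of $A\otimes_KK_v$. The $e_v$-th powers are open in this unit group. By weak approximation there is a $\mu\in A^\times$ such that $\mu/\mu_v$ is an $e_v$-th power for every $v\in\Sigma$.

Let $e$ be a large common multiple of $e_0$ and the $e_v$. By Lemmata~\ref{lem:covers} and~\ref{lem:large} there is a regular curve of type $(e,\mu\B a)$ over every $K_v$, and we may take it to be very free when $v$ is archimedean. Replace $\B a$ by an integral multiple of $\mu\B a$, reduced modulo $g$. This does not change $\varphi$.

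We apply Lemma~\ref{lem:major} with
\[
\B f=\B f(\,\cdot\,;1),\qquad\B f^{(P)}=\B f(\,\cdot\,;P),\qquad P=i!+1\quad(i\to\infty).
\]
Its hypotheses hold by weighted homogeneity and Lemma~\ref{lem:hyp}. By \eqref{tails} we have $\chi_p>0$ for all $p$ greater than some $p_1$. Now multiply $\B a$ by an integer, composed of primes $p\le p_1$, that clears the denominators of the chosen regular curves above these primes. The densities at $p>p_1$ are unchanged. Those at $p\le p_1$ become positive, because $g$ is monic and so integral vectors $\B x$ correspond to integral vectors $\B y$. For the new system we therefore have $\F S(\B 0)>0$.

Choose $w$ to be positive at the non-singular zero of $\B f$ given by the archimedean curves, and supported close to it. Then $\F J(\B 0)>0$. For large $i$, Lemma~\ref{lem:major} provides an integral zero of $\B f(\,\cdot\,;P)$ of positive weight. The corresponding vector $\B x\in\oo[t]^s$ satisfies
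\[
F(\B x)=0,\qquad\B x\equiv P^k\B a\pmod g,
\]
and $P^{-k}\B x$ is close to a very free curve at each archimedean place. Being free of base points and being very free are open conditions. Hence $\B x$ defines a very free morphism $\P^1\to X$ over $K$ that extends $\varphi$.
\end{proof}

\end{document}
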